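# Supercritical self-similar measures with dense algebraic rotations are absolutely continuous

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\nu$ be a non-atomic self-similar measure on $\mathbb R^d$, $d\ge3$, whose rotations have algebraic entries and generate a dense subgroup of $SO(d)$. We prove that $\nu$ is absolutely continuous whenever its random walk entropy $h$ and Lyapunov exponent $\chi$ satisfy $h>d\chi$. This threshold is sharp. The contraction ratios, translations and weights are arbitrary, no separation is assumed, and there are no exceptional parameters. We also prove that $\dim\nu=\min\{d,h/\chi\}$ for all such measures.

## 1. Introduction

Let $f_i(x)=r_iO_ix+t_i$ be finitely many similarities of $\mathbb R^d$, with $0<r_i<1$ and $O_i\in O(d)$. Let $(p_i)$ be a positive probability vector, and let $\nu=\sum p_if_i\nu$ be the self-similar measure. Write $g_n$ for the composition of $n$ independent maps chosen with probabilities $p_i$. With logarithms in base 2, put
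$$h=\lim_{n\to\infty}\frac{H(g_n)}n,\qquad \chi=-\sum p_i\log r_i .$$
If there are no exact overlaps, then $h=-\sum p_i\log p_i$.

One always has $\dim\nu\le h/\chi$, so $\nu$ is singular if $h<d\chi$. A folklore conjecture says that $\nu$ is absolutely continuous if $h>d\chi$, provided the $O_i$ act irreducibly and the $f_i$ have no common fixed point. Kittle and Kogler state it as [KK1, Conjecture 1.3] and describe it as "completely open and not known for any class of self-similar measures". For algebraic systems the question was raised by Hochman [Ho, §1.2].

### Previous results

- Lindenstrauss and Varjú [LV] proved absolute continuity for $d\ge3$ when the rotations have a spectral gap and all $r_i$ are sufficiently close to 1.
- Kittle and Kogler [KK1] proved it when $h/\chi>C\max\{1,\log(S/h)\}^2$. Here $S$ is an exponential separation rate, and $C$ is a large constant depending on the rotations and weights.
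- Results that reach the threshold, such as [So1, Sh, SSS, So2], hold only for typical parameters.
- Algom, Rodriguez Hertz and Wang [ARW] gave an explicit spectral criterion for smoothness of projections, and a smooth example in $\mathbb R^3$ with ratio $0.9885$. Jin and Sahlsten [JS] then showed that, for dense rotations and $d\ge3$, every $k$-dimensional projection of a self-similar set of dimension greater than $k$ has positive volume. These projection theorems require $k<d$.
- The formula $\dim\nu=\min\{d,h/\chi\}$ is known for irreducible systems with exponential separation [Ho]. Without separation it was recently proved on the line [OA, KK2]. As explained in [KK2], that method extends to virtually solvable rotation groups and leaves the general case open.

### New results

Let $\Gamma$ be the group generated by the $O_i$, let $G$ be its closure, and let $G^\circ$ be the identity component of $G$.

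**Theorem 1.1.** *Let $d\ge3$. Assume that*

1. *the $O_i$ have algebraic entries;*
2. *$G^\circ$ is semisimple and acts irreducibly on $\mathbb R^d$, for example $G=SO(d)$ or $G=O(d)$;*
3. *the $f_i$ have no common fixed point.*

*If $h>d\chi$, then $\nu$ is absolutely continuous. In all cases, $\dim\nu=\min\{d,h/\chi\}$.*

By [KK3, Theorem 1.1], the density then lies in $L^q$ for some $q>1$. When $d=3$, assumption 2 says only that $\Gamma$ is infinite and irreducible. The theorem does not cover $d\le2$ or transcendental rotations, and it does not decide absolute continuity when $h=d\chi$.

Taking $p_i=r_i^s$, where $\sum r_i^s=1$, gives a statement about sets.

**Corollary 1.2.** *Assume 1–3 and that there are no exact overlaps. Then the attractor has dimension $\min\{d,s\}$, and it has positive Lebesgue measure if $s>d$.*

The rotations $O_1,O_2$ by $\arccos(3/5)$ about two coordinate axes of $\mathbb R^3$ generate a free group [Sw]. This yields a three-dimensional analogue of the Bernoulli convolutions with no exceptional parameters.

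**Corollary 1.3.** *The equal-weight measure for $\{\lambda O_1x,\ \lambda O_2x+e_1\}$ is singular for $\lambda<2^{-1/3}$ and absolutely continuous for every $\lambda\in(2^{-1/3},1)$.*

### Outline

When $h>d\chi$, exponentially many differently rotated cylinders of generation $n$ lie over a typical point (§3). We show that their fine oscillations cancel.

If they did not, the Balog–Szemerédi–Gowers theorem would put many of their relative positions in one approximate group of isometries (§6). Iterated commutators force this approximate group to contain large clusters just above the scale of oscillation (§5). On such a cluster the action linearizes, and the random rotations inside $\nu$ produce cancellation (§4).

Several ideas are borrowed. Combining full dimension with a small amount of smoothing is due to Shmerkin [Sh]. The use of approximate groups follows Bourgain and Gamburd [BG], and the contraction of commutators goes back to Zassenhaus. Linearization is used as in [Ho], and the spectral gap as in [ARW]. Section 3 adapts the entropy inequality of [OA, KK2], the variance summation of [KK1], and block conditioning in the spirit of [SSS].

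## 2. Preliminaries

Assumptions 1–3 are in force throughout, and constants may depend on the system. After rescaling, each $f_i$ maps the closed unit ball into itself. Put $r_*=\min r_i$.

For a word $w$, write $f_w(x)=r_wO_wx+t_w$, and let $p_w$ be its weight. Let $\Lambda(\rho)$ be the set of minimal words with $r_w\le\rho$. Then $\nu=\sum_{w\in\Lambda(\rho)}p_wf_w\nu$. Let $\Gamma_n$ be the set of products of at most $n$ of the $O_i^{\pm1}$. Write
$$g_n(x)=R_nU_nx+X_n,\qquad L_n=R_nU_n,\qquad Q_n=\lfloor X_n/R_n\rfloor\in\mathbb Z^d,$$
where $R_n$ is the ratio and $U_n$ the rotation. Put $h_L=\lim H(L_n)/n$.

We view affine maps as $(d+1)\times(d+1)$ matrices with the Hilbert–Schmidt norm. The isometry group has dimension $D=d(d+1)/2$. The metric $\|y-y'\|$ on it is left invariant, and the group operations are Lipschitz on bounded sets. The rotation part of an isometry $y$ is $O(y)$. We write $\mathcal N_\delta$ for the covering number by $\delta$-balls, and $E^{(\delta)}$ for the $\delta$-neighbourhood of $E$.

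### Quoted results

**(F1)** The measure $\nu$ is exact dimensional [FH], and its $L^q$ dimension tends to $\dim\nu$ as $q\downarrow1$ [SS, Theorem 5.1]. By Markov's inequality, if $\dim\nu=d$, then for all $\varepsilon,C_0>0$ there is $c>0$ such that
$$\nu\{x:\nu(B(x,C_0\rho))>\rho^{d-\varepsilon}\}\le\rho^c\quad\text{for small }\rho.$$

**(F2)** For a discrete random variable $Y$, let $\mathcal I(Y)$ be minus the logarithm of the probability of the value taken by $Y$. Then $\mathcal I(g_n)/n\to h$ and $\mathcal I(L_n)/n\to h_L$ almost surely [KV].

**(F3)** Suppose $\dim\nu<\min\{d,H(p)/\chi\}$. Then, for every $q>1$, the entropy of $g_n$ at resolution $2^{-qn}$, given $X_n$ at resolution $2^{-\chi n}$, is $o(n)$ [Ho, Theorem 1.5 and Corollary 1.6].

**(F4)** A finitely generated dense subgroup of $G^\circ$ consisting of algebraic matrices has no almost invariant vectors in $L^2_0(G^\circ)$. See [BG, BS] for simple groups and [HS, Theorem 1.4] for semisimple groups. These results apply because $G$ is the Zariski closure of $\Gamma$, so its Lie algebra has an algebraic basis.

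**(F5)** For each compact set $\Omega$ of isometries there is $C_\Omega$ with the following property. Let $B\subset\Omega$ be $\delta$-separated, where $\delta<1$, and let $M\ge2$. Suppose that a union of at most $M|B|$ balls of radius $\delta$ contains $y^{-1}y'$ for at least $|B|^2/M$ pairs $(y,y')\in B^2$. Then there are a symmetric set $\mathcal A\ni I$ and an isometry $x$ such that $\mathcal A^2$ is covered by $M^{C_\Omega}$ left translates of $\mathcal A$, and
$$\mathcal N_\delta(\mathcal A)\le M^{C_\Omega}|B|,\qquad |B\cap x\mathcal A|\ge M^{-C_\Omega}|B|.$$

This is Tao's metric Balog–Szemerédi–Gowers theorem [T, Theorem 6.10] for the pair $(B^{-1},B)$, whose energy is large by Cauchy–Schwarz. That theorem gives a right translate $\mathcal A_0y$ with large intersection with $B$. To obtain the form above, take $x\in B\cap\mathcal A_0y$ and $\mathcal A=x^{-1}\mathcal A_0^2x$.

### Three basic lemmas

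**Lemma 2.1.** *There is $\beta\in(0,1/2]$ such that, for all $\ell\ge0$ and nonzero $\xi,v\in\mathbb R^d$,*
$$\big|\mathbb E\,e^{i\langle U_\ell\xi,v\rangle}\big|\le C(|\xi||v|)^{-\beta}+C2^{-\beta\ell}(1+|\xi||v|).\tag{2.1}$$
*Moreover $h_L>0$, and there are $\ell_0$ and $c>0$ such that*
$$\mathbb E\langle U_{\ell_0}\xi,v\rangle^2\ge c|\xi|^2|v|^2.\tag{2.2}$$

*Proof.* Let $PF(k)=\sum p_iF(kO_i)$, and let $\mathcal L\subset L^2(G)$ consist of the functions with mean zero on every component. We claim that $P$ has spectral radius less than 1 on $\mathcal L$.

Otherwise there are unit vectors $F_j\in\mathcal L$ and $|\zeta|=1$ with $PF_j-\zeta F_j\to0$. By uniform convexity, $F_j(\cdot\,O_i)-\zeta F_j\to0$ for each $i$. So the $F_j$ are almost invariant under the commutator subgroup of $\Gamma\cap G^\circ$. That subgroup is dense in the semisimple group $G^\circ$, and hence contains a finitely generated dense subgroup. This contradicts (F4).

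Write $e^{i\langle k\xi,v\rangle}=F'(k)+F''(k)$, with $F'\in\mathcal L$ and $F''$ locally constant. The function $P^\ell F'$ has $L^2$ norm at most $C2^{-c\ell}$ and Lipschitz constant at most $C(1+|\xi||v|)$. Its supremum is therefore at most $C2^{-\beta\ell}(1+|\xi||v|)$ for some $\beta>0$.

For unit vectors $\xi',v'$, irreducibility shows that the analytic function $\langle k\xi',v'\rangle$ has mean zero on each component and does not vanish identically there. By compactness, at every point some derivative of bounded positive order is uniformly bounded below. Van der Corput's lemma [St, Ch. VIII, §2.2] gives $|F''|\le C(|\xi||v|)^{-\beta}$, after decreasing $\beta$. Evaluating $P^\ell(F'+F'')$ at the identity proves (2.1).

Choose $|\xi||v|$ and then $\ell_0$ so that the right side of (2.1) is at most $1/2$. Then (2.2) follows from $1-\cos u\le u^2/2$ and homogeneity.

Finally, average (2.1) over frequencies in $[-T,T]$, with $T\ge1$. Every atom of $\langle U_\ell e_1,e_1\rangle$ then has mass at most $CT^{-\beta}+C2^{-\beta\ell}T$. Taking $T=2^{\beta\ell/2}$ gives $h_L>0$. ∎

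**Lemma 2.2.** *There is $A\ge1$ such that, for all $n\ge1$:*

*(a) Distinct elements of $\Gamma_n$ are at distance at least $2^{-An}$.*

*(b) For $O\in\Gamma_n$, the nonzero eigenvalues of $O-I$ and of $W\mapsto OWO^{-1}-W$ have modulus at least $2^{-An}$.*

*(c) A commuting subset of $\Gamma_n$ has at most $(2n)^A$ elements.*

*Proof.* Let $\Bbbk$ be the number field generated by the entries of the $O_i$, and let $q\in\mathbb N$ be a common denominator. For $O\in\Gamma_n$, the entries and eigenvalues of $q^nO^{\pm1}$ are algebraic integers of bounded degree. All their conjugates have modulus at most $C^n$. Since a nonzero algebraic integer has norm of modulus at least 1, (a) and (b) follow.

For (c), diagonalize the commuting set simultaneously. It generates a $\Bbbk$-algebra of dimension at most $d$. So, for each $j$, the $j$-th eigenvalues $\lambda$ of its members lie in a single field of degree at most $d$ over $\Bbbk$. Let $S$ be the set of places of this field that are infinite or divide $q$. Its cardinality is bounded. We have $|\lambda|_v=1$ outside $S$, and $|\log|\lambda|_v|\le Cn$ on $S$.

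If two vectors $(\log|\lambda|_v)_{v\in S}$ lie in the same unit cube, the quotient of the two eigenvalues has bounded degree and height. By Northcott's theorem there are boundedly many such quotients. So each eigenvalue takes at most $(Cn)^C$ values. ∎

**Lemma 2.3.** *After decreasing $\beta$, if $Y$ is the difference of two distinct affine maps, then*
$$\nu\{x:|Y(x)|\le s\|Y\|\}\le Cs^\beta\quad\text{for all }s>0.$$

*Proof.* The affine span of $\operatorname{supp}\nu$ is invariant and is not a point, so it is $\mathbb R^d$. By compactness there are $k$ and $s_0>0$ such that the $s_0$-neighbourhood of any hyperplane misses some $f_w(\operatorname{supp}\nu)$ with $|w|=k$.

Let $m(s)$ be the supremum of the masses of $s$-neighbourhoods of hyperplanes. Then $m(s)\le(1-\min p_i^k)\,m(s/r_*^k)$ for $s\le s_0$, so $m(s)\le Cs^\beta$. Apply this to the coordinate of $Y$ of largest norm. If its linear part is small compared with $\|Y\|$, that coordinate is instead bounded below by $c\|Y\|$ on the unit ball. ∎

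## 3. The position of a cylinder does not determine its rotation

**Proposition 3.1.** *We have $\dim\nu=\min\{d,h/\chi\}$. If $h>d\chi$, there is $c_0>0$ such that, with probability tending to 1, the value taken by $U_n$ has conditional probability at most $2^{-c_0n}$ given $(R_n,Q_n)$.*

For a bounded random vector $Y$, put
$$H(Y;\rho)=\int_{[0,1]^d}H(\lfloor Y/\rho+u\rfloor)\,du,\qquad \Delta(Y;\rho)=H(Y;\rho)-H(Y;2\rho).$$
The quantity $\Delta$ is the average entropy of the distribution of mass among the $2^d$ children of a cube of side $2\rho$. It lies in $[0,d]$, is translation invariant, and is concave in the law of $Y$.

Shifting a grid changes entropy by $O(1)$. Changing its side from $\rho$ to $\rho'$ changes entropy by at most $d|\log(\rho/\rho')|+O(1)$. The ratio $R_n$ takes polynomially many values, and $\mathbb E|\log R_n+\chi n|=o(n)$. Also $X_n$ is within $R_n$ of $\lim X_m$, which has law $\nu$. Exact dimensionality therefore gives
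$$H(R_n,Q_n)=n\chi\dim\nu+o(n).\tag{3.1}$$

The next lemma is a $d$-dimensional variant of [OA, Lemma 3.2] and [KK2, Theorem 1.3]. For a finitely valued random vector $X$, let $v_k(X)$ be the maximum of
$$\mathbb P(2^{-k-1}<|X-X'|\le2^{-k})$$
over all exchangeable pairs $(X,X')$ with the given marginal law.

**Lemma 3.2.** *If $S$ is the sum of $M$ independent copies of $X$, then for every integer $m$,*
$$M\big(H(X)-H(X;2^{-m})\big)\le H(S)+C_{M,d}\sum_{k\ge m-d}v_k(X).$$

*Proof.* Let $\mathbf X=(X^1,\dots,X^M)$ be the copies. For each $k\ge m$, take an independently and uniformly shifted grid of side $2^{-k}$. Let $\mathcal Q_k$ list the cells containing the $X^i$. Entropies are computed for fixed grids and then averaged. Since $\mathcal Q_k$ determines $\mathbf X$ for large $k$,
$$M\big(H(X)-H(X;2^{-m})\big)-H(S)\le H(\mathbf X\mid\mathcal Q_m,S)\le\sum_{k\ge m}H(\mathcal Q_{k+1}\mid\mathcal Q_k,S).$$

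Fix the $k$-th grid and condition on $\mathcal Q_k$. The $X^i$ remain independent. Let $x_i$ be their means, and put $Y_i=2^k(X^i-x_i)$. Let $s$ be $2^k$ times the least distance from an $x_i$ to a wall of the next grid. It is a minimum of $dM$ variables that are uniform on $[0,1/4]$, so its density is at most $4dM$.

Fix the next grid as well, and set
$$E_1=\{\max|Y_i|\ge s\},\qquad E_2=\Big\{\Big|\sum Y_i\Big|\ge \frac s2\Big\},\qquad \pi=\sum_i\mathbb P\Big(|Y_i|\ge\frac s{2M}\Big).$$
Then $\mathbb P(E_1\cup E_2)\le\pi$. On $E_1\setminus E_2$, two different $Y_i$ have norm at least $s/2M$. By independence, $\mathbb P(E_1\setminus E_2)\le\pi^2$.

The sum $S$ determines whether $E_2$ occurs. The variable $\mathcal Q_{k+1}$ is constant outside $E_1$ and takes at most $3^{dM}$ values. The binary entropy of $p$ is at most $2\sqrt p$. Hence
$$H(\mathcal Q_{k+1}\mid S)\le H(1_{E_1\setminus E_2})+\pi\,dM\log3\le C\pi.$$
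Averaging over $s$ bounds this by $C\sum_i\mathbb E|Y_i|$.

Now undo the conditioning. Let $X'$ be a conditionally independent copy of $X$, given the $k$-th grid and the cell of $X$. The pair $(X,X')$ is exchangeable and $|X-X'|\le2^{d-k}$. Therefore
$$H(\mathcal Q_{k+1}\mid\mathcal Q_k,S)\le C2^k\,\mathbb E|X-X'|\le C\sum_{j\ge k-d}2^{k-j}v_j(X).$$
Summing over $k\ge m$ proves the lemma. ∎

**Lemma 3.3.** *At least one of the following holds:*

*(i) $H(L_n,Q_n)=hn+o(n)$;*

*(ii) $H(Q_n\mid L_n)=d\chi n+o(n)$.*

*Proof.* Suppose (i) fails. Then $H(X_n\mid L_n,Q_n)\ge cn$ for some $c>0$ and infinitely many $n$. In Steps 1 and 2, $n$ is a large integer of this kind.

*Step 1: close pairs with equal linear parts.* Let
$$\omega=(L_\ell,L_{2\ell},\dots,L_{\lfloor n/\ell\rfloor\ell},L_n).$$
For a large fixed $\ell$,
$$H(\omega\mid L_n)\le\frac n\ell H(L_\ell)-h_Ln+O_\ell(1)\le cn/4.$$
Thus $H(X_n\mid\omega,Q_n)\ge3cn/4$.

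Put $\gamma=c/(8d)$, $m=\lceil(\chi+2\gamma)n\rceil$ and $\mathcal G=\{R_n>2^{-(\chi+\gamma)n}\}$. Let $X^\omega$ have the law of $X_n$ given $\omega$. Changing scale from $R_n$ to $2^{-m}$ costs at most $cn/4+o(n)$ on average. Also $\mathbb P(\mathcal G)\to1$ and $H(X^\omega)=O(n)$. Hence
$$\mathbb E\big[1_{\mathcal G}\big(H(X^\omega)-H(X^\omega;2^{-m})\big)\big]\ge cn/2-o(n).$$

We have $X^\omega=\sum_{j\le n/\ell}L_{j\ell}\tau_j$, with each $\tau_j$ in the finite set $\{t_w:|w|\le\ell\}$. So a sum of $M$ copies of $X^\omega$ takes at most $(M+1)^{C_\ell n}$ values. Apply Lemma 3.2 with a fixed $M$ satisfying $Mc/4>C_\ell\log(M+1)$. We obtain $c'>0$, independent of $n$, such that
$$\sum_{k\ge m-d}v_{n,k}\ge c'n,\qquad\text{where } v_{n,k}=\mathbb E[1_{\mathcal G}\,v_k(X^\omega)].\tag{3.2}$$
For each $n$, only finitely many terms are nonzero.

*Step 2: switches.* A *switch* is an exchangeable pair $(w,w')$ of random words with equal lengths and equal linear parts, such that $w$ is distributed as the random sequence of letters stopped at a bounded stopping time. Its *displacement* is $z=(t_w-t_{w'})/2$.

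Given $n$ and $k$, construct a switch as follows.

- Sample $\omega$, and then an exchangeable pair attaining $v_k(X^\omega)$.
- Sample words $w,w'$ of length $n$ independently from their conditional laws given these two values of $(\omega,X_n)$.
- Declare success if $\mathcal G$ occurs and $2^{-k-1}<|t_w-t_{w'}|\le2^{-k}$. On failure, replace $w'$ by $w$.
- Append the same infinite random word to both, and cut each when its ratio first becomes at most $2^{-(\chi+\gamma)n}$. On success, this happens after the $n$-th letter.
- Prefix both with the same independent random word of length $\ell_0$.

By (2.2), this switch satisfies
$$r_*r_w\ge2^{-b},\qquad |z|\le2^{-k},\qquad \mathbb P(z\ne0)=v,\qquad \mathbb E\,zz^{\mathsf T}\ge c_1v4^{-k}I.\tag{3.3}$$
Here $v=v_{n,k}$, the constant $c_1>0$ is fixed, and $b=(\chi+\gamma)n+O(1)$ is an integer independent of $k$.

By (3.2), the sum of the $v_{n,k}$ over some residue class of $k\ge m-d$ modulo $b$ is bounded below independently of $n$. These $k$ satisfy $k-b\ge\gamma n-O(1)$. Use such a class for each of many rapidly increasing values of $n$. We obtain a finite list of switches with parameters $(k_j,b_j,v_j)$, $1\le j\le J$, such that
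$$k_j-b_j\ge k_{j+1}\quad(\text{with }k_{J+1}=0),$$
and such that $V=\sum v_j$ is as large as we wish.

*Step 3: all switches act at one scale.* Fix an integer $s>k_1$. Generate the random sequence of letters as follows. For $j=1,\dots,J$, draw independent letters until the total ratio first becomes at most $2^{k_j-s}$. Then sample the $j$-th switch, and insert $w$ or $w'$ according to an independent fair sign $\epsilon_j$. By (3.3), the total ratio afterwards exceeds $2^{k_{j+1}-s}$. After the last switch, continue with independent letters. By the stopping time property, the resulting letters are independent with law $(p_i)$.

Let $\mathcal F$ record all the sampled data except the signs. Let $N$ be large and $s\le(\chi-\varepsilon)N$. The event that all switches end by time $N$ belongs to $\mathcal F$ and contains $\{R_N\le2^{-s}\}$. Its probability is therefore $1-o(1)$, uniformly in $s$. On this event $L_N$ is $\mathcal F$-measurable, and
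$$X_N=x+2^{-s}\sum_j\epsilon_jZ_j,$$
where $x$ and the $Z_j$ are $\mathcal F$-measurable. Here $2^{-s}Z_j$ is the $j$-th displacement multiplied by the linear part of the preceding word, so $|Z_j|\le1$.

Given the earlier data, $Z_jZ_j^{\mathsf T}$ has mean between $c_1r_*^2v_jI$ and $v_jI$, and second moment at most $v_j$. Chebyshev's inequality for martingale differences shows that, with probability $1-O(1/V)$,
$$c_2VI\le\sum Z_jZ_j^{\mathsf T}\le2VI.$$
In that case the conditional law $\theta$ of $\sum\epsilon_jZ_j$ has second moment $O(V)$, and
$$|\hat\theta(\xi)|=\prod_j|\cos\langle Z_j,\xi\rangle|\le e^{-c_2V|\xi|^2/2}\qquad(|\xi|\le1).$$

Let $\varphi$ be a Schwartz function with $\hat\varphi$ supported in a compact subset of $\{0<|\xi|\le1\}$. Then $\|\theta*\varphi\|_\infty$ is exponentially small in $V$, and $\int_{|x|>V}|\theta*\varphi|=O(1/V)$. So $\|\theta*\varphi\|_1\to0$ uniformly as $V\to\infty$.

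Consider the distribution of $\theta$ among the children of a cube of side $2\rho$. Its average $\ell^1$ distance from the uniform distribution is a sum of $2^d$ terms $\|\theta*\rho^{-d}\varphi_e(\cdot/\rho)\|_1$, where the $\varphi_e$ are fixed integrable functions of mean zero. Approximate each $\varphi_e$ in $L^1$ by a function whose Fourier transform lies in $C_c^\infty(\mathbb R^d\setminus\{0\})$. Choose $\rho=2^{j_0}$ large, and then $V$ large. The preceding paragraph makes $\Delta(\theta;2^{j_0})$ as close to $d$ as we wish.

By concavity, we can therefore fix $j_0$ and the switches so that, for all large $N$,
$$\Delta(X_N;2^{j_0-s}\mid L_N)\ge d-\varepsilon\qquad\text{for }k_1<s\le(\chi-\varepsilon)N.$$
Summing over $s$ gives $H(Q_N\mid L_N)\ge(d-\varepsilon)(\chi-\varepsilon)N-o(N)$. The upper bound in (ii) follows from (3.1). Since $\varepsilon$ is arbitrary, (ii) holds. ∎

*Proof of Proposition 3.1.* By (3.1), $\dim\nu\le\min\{d,h/\chi\}$. Suppose the inequality is strict. Then (3.1) rules out (ii), and (i) gives
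$$H(U_n\mid R_n,Q_n)=(h-\chi\dim\nu)n+o(n).$$
By Lemma 2.2(a), $U_n$ is determined by $g_n$ at resolution $2^{-(A+1)n}$ for large $n$. So (F3) says that the left side is $o(n)$, a contradiction.

Now let $h>d\chi$. For each $\varepsilon>0$, with probability tending to 1 the pair $(R_n,Q_n)$ lies in a fixed set of size $2^{(d\chi+\varepsilon)n}$. Together with (F2), this gives the following bounds in probability:
$$\mathcal I(R_n,Q_n)\le d\chi n+o(n),\qquad \mathcal I(L_n,Q_n)\le h'n+o(n),$$
where $h'=\min\{h,h_L+d\chi\}$.

The variable $\mathcal I(L_n,Q_n)/n$ is bounded, and by Lemma 3.3 its mean is at least $h'-o(1)$. Hence it converges to $h'$ in probability. Since $h_L>0$, we have $h'>d\chi$. The conditional probability in the statement equals $2^{\mathcal I(R_n,Q_n)-\mathcal I(L_n,Q_n)}$, so any positive $c_0<h'-d\chi$ works. ∎

## 4. Cancellation over a cluster of isometries

From now on $\dim\nu=d$. Let $\kappa$ be a smooth radial probability density supported in the unit ball. Put
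$$\kappa_\delta=\delta^{-d}\kappa(\cdot/\delta),\qquad \psi_\delta=\kappa_{\delta/2}-\kappa_\delta.$$
Isometries act on functions by $yF=F\circ y^{-1}$. This action commutes with convolution by $\psi_\delta$. Fix
$$\alpha=\min\Big\{\frac14,\ \frac{\beta}{10\log(1/r_*)}\Big\}.$$

**Lemma 4.1.** *For each $\varepsilon>0$ there is $\varepsilon'>0$ such that, for all small $\delta$, there is a measure $\nu^\flat\le\nu$ of mass at least $1-\delta^{\varepsilon'}$ for which $F=\nu^\flat*\psi_\delta$ has the following properties.*

*(a) $\|F\|_\infty\le C\delta^{-\varepsilon}$.*

*(b) Let $0<\tau\le\alpha$ and $N\ge\delta^{-\tau}$. Let $y_1,\dots,y_N$ be isometries with*
$$\delta^{1-\tau}\le\|y_i-y_j\|\le\delta^{1-\alpha}\qquad(i\ne j).$$
*Then, for all signs $\epsilon_i$,*
$$\Big\|\frac1N\sum_i\epsilon_i\,y_iF\Big\|_1\le\delta^{\beta\tau/4-\varepsilon}.$$

*Proof.* Put $\rho=\delta^{1-\alpha}$. Let $\nu'$ be the restriction of $\nu$ to
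$$\{x:\nu(B(x,2\delta^\alpha/r_*))\le\delta^{\alpha(d-\varepsilon)}\}.$$
Define
$$\mathcal W=\{w\in\Lambda(\rho):\nu(B(t_w,5\rho))\le\rho^{d-\varepsilon}\},\qquad \nu^\flat=\sum_{w\in\mathcal W}p_wf_w\nu'.$$
For $w\in\Lambda(\rho)\setminus\mathcal W$, the measure $f_w\nu$ is carried by points $x$ with $\nu(B(x,6\rho))>\rho^{d-\varepsilon}$. So (F1) gives the required mass bound.

The words of $\mathcal W$ whose cylinders meet a given $\delta$-ball have total weight at most $\rho^{d-\varepsilon}$. Each $f_w\nu'$ gives that ball mass at most $\delta^{\alpha(d-\varepsilon)}$. Hence $\nu^\flat(B(x,\delta))\le\delta^{d-\varepsilon}$, which proves (a).

For (b), let $s\in[\delta^\alpha,\delta^\alpha/r_*]$ and put $F_s=\nu'*\psi_s$. For $T\ge1$, Plancherel's theorem gives
$$\int_{|\xi|\le T/s}|\widehat{\nu'}|^2\le C\|\nu'*\kappa_{s/T}\|_2^2\le CT^d\delta^{-\varepsilon}.$$
Since $\hat\psi_1$ is a Schwartz function vanishing at 0, it follows that
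$$\int|\hat F_s(\xi)|^2\big(|s\xi|^{-\beta}+1+|s\xi|\big)\,d\xi\le C\delta^{-\varepsilon}.\tag{4.1}$$

By left invariance we may assume $y_1=I$. Put $Y_i=y_i-I$, so that $\|Y_i\|\le\rho$. The triangle inequality and a change of variables give
$$\Big\|\frac1N\sum_i\epsilon_iy_iF\Big\|_1\le\sum_{w\in\Lambda(\rho)}p_w\Big\|\frac1N\sum_i\epsilon_i(f_w^{-1}y_if_w)F_{\delta/r_w}\Big\|_1.\tag{4.2}$$

*Linearization.* Write $w=uw'$ with $u\in\Lambda(\delta^{1/2})$. For $|x|\le1$,
$$f_w^{-1}y_if_w(x)=x+r_w^{-1}O_w^{-1}Y_i(f_wx)=x+r_w^{-1}O_w^{-1}Y_i(t_u)+O(\delta^{1/2}).$$
Replacing the isometries in (4.2) by these translations costs $O(\delta^{1/2-\alpha})=O(\delta^{1/4})$.

The translations are bounded, so the resulting functions are supported in a fixed ball. By Cauchy–Schwarz, the right side of (4.2) is at most
$$C\delta^{1/4}+C\Big(\sum_wp_w\Psi(u,r_w,O_{w'})\Big)^{1/2},$$
where
$$\Psi(u,r,O)=\Big\|\frac1N\sum_i\epsilon_iF_{\delta/r}(\cdot-O^{-1}v_i)\Big\|_2^2,\qquad v_i=r^{-1}O_u^{-1}Y_i(t_u).$$

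*Averaging the rotation.* We have $r_{w'}\le\delta^{1/5}$ for small $\delta$. By the choice of $\alpha$, the length $\ell=|w'|$ satisfies $2^{-\beta\ell}\le\delta^{2\alpha}$. There are at most $(\log(1/\delta))^C$ possible pairs $(r_w,\ell)$. Since $\Psi\ge0$, summing over these pairs gives
$$\sum_wp_w\Psi(u,r_w,O_{w'})\le\sum_{(r,\ell)}\ \sum_{u\in\Lambda(\delta^{1/2})}p_u\,\mathbb E\,\Psi(u,r,U_\ell).$$
With $s=\delta/r$, Plancherel's theorem gives
$$\mathbb E\,\Psi(u,r,U_\ell)\le\frac C{N^2}\sum_{i,j}\int|\hat F_s(\xi)|^2\,\big|\mathbb E\,e^{i\langle U_\ell\xi,v_i-v_j\rangle}\big|\,d\xi.$$

Fix $i\ne j$. The cylinder of $u$ lies within $\delta^{1/2}$ of $t_u$. So, by Lemma 2.3,
$$|(Y_i-Y_j)(t_u)|\ge\delta^{\tau/2}\|Y_i-Y_j\|$$
outside a set of words $u$ of total weight $O(\delta^{\beta\tau/2})$. When this inequality holds, $s\delta^{-\tau/2}\le|v_i-v_j|\le C$. Then (2.1) bounds the last expectation by
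$$C\delta^{\beta\tau/2}|s\xi|^{-\beta}+C\delta^\alpha(1+|s\xi|).$$
For the exceptional $u$, and for $i=j$, bound it by 1. By (4.1),
$$\sum_up_u\,\mathbb E\,\Psi(u,r,U_\ell)\le C\delta^{-\varepsilon}\big(N^{-1}+\delta^{\beta\tau/2}\big)\le C\delta^{\beta\tau/2-\varepsilon}.$$
Sum over $(r,\ell)$ and take square roots. The spare factor $\delta^{\varepsilon/2}$ absorbs the constants and logarithms, uniformly in $\tau$. This proves (b). ∎

## 5. Commutators create clusters

Fix
$$K=\max\{6A/\alpha,\ 2\log(1/r_*)\}.$$
Let $\Omega$ be the compact set of isometries whose translation part has norm at most $d$.

**Lemma 5.1.** *For each $c>0$ there are $k\in\mathbb N$ and $c'>0$ such that the following holds for large $n$ and $2^{-2Kn}\le\delta\le2^{-Kn}$. Let $E\subset\Omega$ consist of at least $2^{cn}$ isometries with distinct rotation parts in $\Gamma_n$. Then $(E^{-1}E)^k$ contains a $\delta$-separated set of at least $2^{c'n}$ points, all within $2^{5An}\delta$ of the identity.*

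*Proof.* *Step 1: an element with many conjugates.* Put $c_1=c/(3D)$. By pigeonholing and left translation, there is $Z\subset E^{-1}E$ within $2^{-c_1n}$ of the identity, with $|Z|\ge2^{cn/2}$ and with distinct rotation parts in $\Gamma_{2n}$.

Put $c_2=c/(4d^2)$. We claim that, for some $b\in Z$, the conjugates $O(z)O(b)O(z)^{-1}$ with $z\in Z$ take at least $2^{c_2n}$ values.

Suppose not. Choose at most $d^2$ elements $b_i\in Z$ whose rotations span the same linear space as $O(Z)$. There is $Z'\subset Z$ with $|Z'|\ge2^{cn/4}$ on which each $O(z)O(b_i)O(z)^{-1}$ is constant. Fix $z_*\in Z'$. The matrices $O(z_*)^{-1}O(z)$, $z\in Z'$, commute with every $O(b_i)$. Hence they commute with $O(Z)$, and so with each other. This contradicts Lemma 2.2(c).

Fix such a $b$, and choose $Z_0\subset Z$ giving distinct conjugates, with $|Z_0|\ge2^{c_2n}$. Define
$$\Phi(z)=bzb^{-1}z^{-1}.$$
The elements $\Phi(z)$, $z\in Z_0$, have distinct rotation parts in $\Gamma_{8n}$. Also $\|\Phi(z)-I\|\le C2^{-c_1n}\|z-I\|$ near the identity. So $\mathcal N_\delta(\Phi^{j_1}Z_0)=1$ for some $j_1\ge3$ depending only on $c$ and $K$.

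*Step 2: distances do not collapse too quickly.* Take distinct $z,z'\in Z_0$, and put $z_j=\Phi^j(z)$ and $z_j'=\Phi^j(z')$. Write
$$Y_j=z_j^{-1}z_j'-I=\begin{pmatrix}W_j&v_j\\0&0\end{pmatrix},\qquad b=\begin{pmatrix}O&t\\0&1\end{pmatrix}.$$
Then $\|Y_j\|=\|z_j-z_j'\|$. Direct calculation gives
$$Y_{j+1}=z_j(bY_jb^{-1}-Y_j)z_j'^{-1}=z_j\begin{pmatrix}\mathcal D_1W_j&\ \mathcal D_2v_j-OW_jO^{-1}t\\0&0\end{pmatrix}z_j'^{-1},\tag{5.1}$$
where $\mathcal D_1W=OWO^{-1}-W$ and $\mathcal D_2=O-I$. The outer factors are $I+o(1)$ as $n\to\infty$, and $|t|\le1$.

Both $\mathcal D_i$ are normal operators. By Lemma 2.2(b), their nonzero eigenvalues have modulus at least $\lambda=2^{-2An}$. Therefore
$$\operatorname{dist}(x,\operatorname{im}\mathcal D_i)\le|x|/2\quad\Longrightarrow\quad|\mathcal D_ix|\ge\lambda|x|/2.\tag{5.2}$$
By (5.1), $\|W_{j+1}\|=\|\mathcal D_1W_j\|$ and $W_{j+1}=\mathcal D_1W_j+o(\|W_{j+1}\|)$. Hence (5.2) gives
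$$\|W_{j+1}\|\ge\lambda\|W_j\|/2\qquad(j\ge1).\tag{5.3}$$

We claim that
$$\|Y_{j+1}\|\ge\lambda^2\|Y_j\|/200\qquad(j\ge2).\tag{5.4}$$
If $\|W_j\|\ge\lambda\|Y_j\|/100$, this follows from (5.3). Otherwise $|v_j|\ge0.99\|Y_j\|$, and (5.3) gives $\|W_{j-1}\|\le\|Y_j\|/50$. By (5.1) at step $j-1$, the vector $v_j$ is then within $|v_j|/2$ of $\mathcal D_2v_{j-1}$. Now (5.1) and (5.2) give
$$\|Y_{j+1}\|\ge(1-o(1))\big(\lambda|v_j|/2-\|W_j\|\big)\ge\lambda\|Y_j\|/3.$$
This proves (5.4).

*Step 3: the cluster.* By Lemma 2.2(a) and (5.3), $\|Y_2\|\ge2^{-10An-1}>2\delta$. Thus $\mathcal N_\delta(\Phi^2Z_0)\ge2^{c_2n}$. Put $c'=c_2/j_1$. For some $j$ with $2\le j<j_1$,
$$\mathcal N_\delta(\Phi^jZ_0)\ge2^{c'n}\,\mathcal N_\delta(\Phi^{j+1}Z_0).$$
So at least $2^{c'n}$ points of a maximal $\delta$-separated subset of $\Phi^jZ_0$ are mapped by $\Phi$ into a single $\delta$-ball. By (5.4), their mutual distances are at most $400\lambda^{-2}\delta\le2^{5An}\delta$. Multiply them on the left by the inverse of one of them. The resulting elements are words of bounded length in $E^{-1}E$. ∎

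## 6. Smoothing and the proof of the theorem

**Proposition 6.1.** *Suppose $\dim\nu=d$. For each $c>0$ there is $\gamma>0$ such that the following holds for large $n$ and $2^{-2Kn}\le\delta\le2^{-Kn}$. Let $\eta$ be a finitely supported measure on $\Omega$ of mass at most 1. Suppose that its rotation parts lie in $\Gamma_n$, and that each rotation has mass at most $2^{-cn}$. Then*
$$\Big\|\int(y\nu)*\psi_\delta\,d\eta(y)\Big\|_1\le2^{-\gamma n}.$$

*Proof.* Let $F$ be the function that Lemma 4.1 provides for $\varepsilon$ and $\delta$. It suffices to find $\varepsilon>0$ such that $\|\int yF\,d\eta\|_1\le\delta^\varepsilon$ for all large $n$ and all admissible $\delta,\eta$. Indeed, replacing $\nu^\flat$ by $\nu$ costs at most $2\delta^{\varepsilon'}$.

Suppose there is no such $\varepsilon$. Then there is a sequence of examples with $\varepsilon\to0$ and $n\to\infty$, to which Lemma 4.1 applies, and for which
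$$\Big\|\int yF\,d\eta\Big\|_1>\delta^\varepsilon.$$
Along this sequence, write $a\lessapprox b$ for $a\le2^{o(n)}b$. We have $\|F\|_1\le2$ and $\|F\|_\infty\lessapprox1$.

Let $\phi_0$ be the sign of $\int yF\,d\eta$, and let $\phi_j=F$ for $j\ge1$. These functions are supported in a fixed ball and satisfy $\|\phi_j\|_\infty\lessapprox1$.

*Step 1: sets of correlated copies.* For each fixed $j$ we construct a nonempty $\delta$-separated set $B_j\subset\Omega$, of diameter at most 1, such that
$$|\langle yF,\phi_j\rangle|\gtrapprox1\quad\text{uniformly for }y\in B_j.\tag{6.1}$$

The set where $\langle yF,\phi_0\rangle\ge\delta^\varepsilon/2$ has $\eta$-mass at least $\delta^\varepsilon/4$. It therefore contains a set $B_0$ of diameter at most 1, with distinct rotation parts and $|B_0|\gtrapprox2^{cn}$. This set is $\delta$-separated by Lemma 2.2(a).

Given $B_j$, choose signs $\epsilon_y$ to match those in (6.1). By Cauchy–Schwarz,
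$$|B_j|^2\lessapprox\Big\|\sum_{y\in B_j}\epsilon_y\,yF\Big\|_2^2\le\sum_{y,y'\in B_j}|\langle y^{-1}y'F,F\rangle|.$$
Each term is $\lessapprox1$. Hence $\gtrapprox|B_j|^2$ pairs satisfy $|\langle y^{-1}y'F,F\rangle|\gtrapprox1$.

Take a maximal $\delta$-separated subset of their quotients $y^{-1}y'$. Assign each of these pairs to a point of the subset within $\delta$ of its quotient. Pigeonhole the number of assigned pairs dyadically, and then restrict to a set of diameter at most 1. This gives $B_{j+1}$ satisfying (6.1), each point of which is assigned $\gtrapprox|B_j|^2/|B_{j+1}|$ pairs.

For any set $\mathcal S$ of isometries, count the pairs assigned to $B_{j+1}\cap\mathcal S$ and fix the most frequent first coordinate. This shows that
$$\max_x\frac{|B_j\cap x\mathcal S^{(\delta)}|}{|B_j|}\gtrapprox\frac{|B_{j+1}\cap\mathcal S|}{|B_{j+1}|}.\tag{6.2}$$

*Step 2: an approximate group.* Let $k$ and $c'$ be given by Lemma 5.1 for $c/2$. Let $J$ be a large fixed integer. Since $1\le|B_j|\le C\delta^{-D}$, some $j<J$ satisfies $|B_{j+1}|\le C\delta^{-D/J}|B_j|$. Thus (F5) applies to $B_j$ with $M\lessapprox\delta^{-D/J}$. Let $\mathcal A$ and $x$ be as in (F5), and put $B=B_j\cap x\mathcal A$.

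Applying (6.2) $j$ times gives an isometry $x'$ such that
$$E=B_0\cap(x'\mathcal A)^{(J\delta)}\quad\text{satisfies}\quad|E|\gtrapprox M^{-C_\Omega}2^{cn}.$$
The group operations are Lipschitz on bounded sets, so $B(E^{-1}E)^k$ lies within $O_{k,J}(\delta)$ of $x\mathcal A^{2k+1}$. The latter set is covered by $M^{2kC_\Omega}$ left translates of $\mathcal A$. Hence
$$\mathcal N_\delta\big(B(E^{-1}E)^k\big)\le C_{k,J}\,M^{(2k+2)C_\Omega}|B|.$$
Neither $k$ nor $C_\Omega$ depends on $J$. We may therefore fix $J$ so that, eventually,
$$|E|\ge2^{cn/2},\qquad \mathcal N_\delta\big(B(E^{-1}E)^k\big)\le2^{c'n/3}|B|.\tag{6.3}$$

*Step 3: a cluster in $B$.* Put $\rho=2^{5An}\delta$, and let $T\subset(E^{-1}E)^k$ be the set given by Lemma 5.1. Let $B'$ be a maximal $3\rho$-separated subset of $B$. By left invariance, $B'T$ consists of $|B'||T|$ points that are $\delta$-separated. So (6.3) gives $|B'|\le C2^{-2c'n/3}|B|$. Consequently, some ball of radius $3\rho$ contains at least $2^{c'n/2}$ points of $B$. By the choice of $K$, its diameter is at most $\delta^{1-\alpha}$.

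Put $\tau=\min\{\alpha,\ c'/(5K(D+1))\}$. A ball of radius $\delta^{1-\tau}$ contains at most $C\delta^{-D\tau}$ points of $B$. We can therefore select $N\ge\delta^{-\tau}$ points $y_i$ of the cluster that are $\delta^{1-\tau}$-separated. With suitable signs, (6.1) and Lemma 4.1(b) give
$$1\lessapprox\frac1N\sum_i|\langle y_iF,\phi_j\rangle|\le\Big\|\frac1N\sum_i\epsilon_iy_iF\Big\|_1\|\phi_j\|_\infty\lessapprox\delta^{\beta\tau/4}.$$
Since $\tau>0$ is fixed, this is a contradiction. ∎

*Proof of Theorem 1.1.* The dimension formula is part of Proposition 3.1. Assume $h>d\chi$, so that $\dim\nu=d$. Put
$$a(\delta)=\|\nu*\psi_\delta\|_1,\qquad \bar a(t)=\sup_{\delta\le2^{-t}}a(\delta)\le2.$$

Let $t$ be large, let $\sigma\le2^{-2t}$, and put $n=\lceil\log(1/\sigma)/(2K)\rceil$. Then $n\ge t/K$. Every possible value $R$ of $R_n$ lies in $[2^{-Kn/2},1]$, so
$$2^{-2Kn}\le\sigma/R\le2^{-Kn}\le2^{-t}.$$

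Condition on $(R_n,Q_n)=(R,Q)$. Then $g_n(x)=R(y(x)+Q)$, where
$$y(x)=U_nx+X_n/R-Q$$
is an isometry in $\Omega$. Let $\eta_{R,Q}$ be its conditional law. Self-similarity and scaling give
$$a(\sigma)\le\sum_{R,Q}\mathbb P(R_n=R,\ Q_n=Q)\,\Big\|\int(y\nu)*\psi_{\sigma/R}\,d\eta_{R,Q}(y)\Big\|_1.$$

Split $\eta_{R,Q}$ into the part carried by rotations of mass at most $2^{-c_0n}$, and a remainder. The first part contributes at most $2^{-\gamma n}$, by Proposition 6.1. The remainder contributes at most its mass times $a(\sigma/R)\le\bar a(t)$. By Proposition 3.1, the average mass of the remainder tends to 0. Hence, for all large $t$,
$$\bar a(2t)\le2^{-\gamma t/K}+\tfrac18\,\bar a(t).$$

Iterating gives $\bar a(t)=O(t^{-3})$. In particular,
$$\sum_{j\ge1}\big\|\nu*\kappa_{2^{-j-1}}-\nu*\kappa_{2^{-j}}\big\|_1=\sum_{j\ge1}a(2^{-j})<\infty.$$
So $\nu*\kappa_{2^{-j}}$ converges in $L^1$. It also converges weakly to $\nu$, and therefore $\nu$ is absolutely continuous. ∎
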